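\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\LL}{\mathcal L}
\newcommand{\Min}{\mathcal M}
\newcommand{\dd}{\mathrm d}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Stability of arbitrary soap bubble clusters]{A quantitative isoperimetric inequality for arbitrary soap bubble clusters in dimensions two and three}
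\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for any number of bubbles and any prescribed volumes, the perimeter deficit of a cluster in $\R^2$, $\R^3$, or a flat torus of these dimensions controls a power of its distance from the set of minimizers. No knowledge of the minimizers and no non-degeneracy assumption are needed. We also show that minimizers depend on the volumes in a H\"older way, and that the least perimeter is a subanalytic function of the volumes.
\end{abstract}

\maketitle

\section{Introduction}

The soap bubble problem asks for the least-area way to enclose and separate $N$ given volumes. Minimizers exist \cite{Alm}, and in dimension at most three their singularities are classified \cite{Tay}. Their shape, however, is known only in special cases, such as double and triple bubbles \cite{HMRR,MN}; see also \cite{Sul}. The corresponding stability problem asks whether a cluster with nearly least perimeter is close to a minimizer, with a power rate, as is the case when $N=1$ \cite{FMP}. We show that this is always true in dimensions two and three.

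Let $n\in\{2,3\}$, and let $\M$ be either $\R^n$ or a flat $n$-dimensional torus. An \emph{$N$-cluster} $\E$ is a partition of $\M$, up to null sets, into sets of finite perimeter $\E(0),\dots,\E(N)$ with $|\E(h)|<\infty$ for $h\ge1$. As in \cite[Part IV]{Mag}, we set $\vol(\E)=(|\E(1)|,\dots,|\E(N)|)$ and
\[
P(\E)=\frac12\sum_{h=0}^NP(\E(h))\,,\qquad \dd(\E,\F)=\frac12\sum_{h=0}^N|\E(h)\Delta\F(h)|\,.
\]
We denote by $\pa\E$ the closure of the union of the reduced boundaries of the chambers. For $m$ in the open set $\Omega=\{m\in(0,\infty)^N:\sum_hm_h<|\M|\}$, let
\[
I(m)=\inf\{P(\E):\vol(\E)=m\}\,,
\]
and let $\Min(m)$ be the set of minimizers. Our main result is the following.

\begin{theorem}\label{thm main}
For every $N\ge1$ and every $m\in\Omega$ there exist $\kappa>0$ and $\beta\ge2$ such that
\begin{equation}\label{main}
P(\F)\ge I(m)+\kappa\,\alpha(\F)^\beta\,,\qquad \alpha(\F)=\inf_{\E\in\Min(m)}\dd(\F,\E)\,,
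\end{equation}
for every $N$-cluster $\F$ in $\M$ with $\vol(\F)=m$.
\end{theorem}

\begin{remark}
The theorem covers Kelvin's problem on any flat $3$-torus, with any number of cells. The constants $\kappa$ and $\beta$ depend on $\M$ and $m$ and are not explicit. We do not know whether one can always take $\beta=2$.
\end{remark}

Inequality \eqref{main} was proved with $\beta=2$ for planar double bubbles by Cicalese, Leonardi and Maggi \cite{CLM2}, and for the honeycomb on suitable two-dimensional tori by Caroccia and Maggi \cite{CM}. Both proofs use the explicit form of the minimizers. For general planar clusters, \cite{CLM2} reduces the quadratic inequality to the positivity of the second variation, a property which is not known in general. To the best of our knowledge, no unconditional estimate with a power rate was available for general $N$, even in the plane.

We replace the positivity of the second variation by analyticity. This idea goes back to {\L}ojasiewicz \cite{Loj} and Simon \cite{Sim}. Chodosh, Engelstein and Spolaor \cite{ChES} combined it with the selection principle of Cicalese and Leonardi \cite{CL} to treat a single smooth isoperimetric region in an analytic manifold. Pluda and Pozzetta \cite{PP} used it for planar networks of straight segments, without area constraints.

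For clusters in dimension three the obstacle is the presence of tetrahedral points, near which the faces are only known to be of class $C^{1,\s}$. The global parametrizations of \cite{LM} assume more regularity than this, and they do not range over a fixed Banach space. We construct a chart which contains every nearby almost minimizing cluster (Proposition \ref{prop chart}), and in which the Euler--Lagrange operator is analytic and Fredholm (Proposition \ref{prop G}). The chart combines a rigid motion at each tetrahedral point with a normal displacement decaying faster than linearly there. Ekeland's principle then reduces \eqref{main} to an estimate on the distance from the zero set of this operator, so that no lower bound on the second variation is ever needed.

The same construction describes how minimizers depend on the volumes.

\begin{theorem}\label{thm volumes}
For every $m\in\Omega$ there exist $\e,\theta,C>0$ with the following property. If $|m'-m|<\e$ and $\E'\in\Min(m')$, then there are $\E\in\Min(m)$ and a homeomorphism $f:\pa\E\to\pa\E'$, of class $C^1$ on each closed interface, such that
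\[
\|f-\Id\|_{C^1(\pa\E)}\le C\,|m'-m|^\theta\,.
\]
\end{theorem}

\begin{theorem}\label{thm profile}
The function $I$ is continuous and locally subanalytic on $\Omega$. In particular, it is real analytic outside a relatively closed, locally subanalytic set of dimension at most $N-1$. For $m$ outside this set, all the minimizers have the same pressures, given by $\nabla I(m)$.
\end{theorem}

Section \ref{sec prelim} collects the regularity and compactness properties we need. In section \ref{sec chart} we construct the chart, and in section \ref{sec EL} we study the Euler--Lagrange operator. The three theorems are proved in section \ref{sec proofs}.

\section{Almost minimizing clusters}\label{sec prelim}

By Almgren's theorem \cite[Theorem 29.1]{Mag}, $\Min(m)$ is not empty and its elements have compact boundary. A cluster $\E$ is \emph{$(\Lambda,r_0)$-minimizing} if $P(\E)\le P(\F)+\Lambda\,\dd(\E,\F)$ whenever $\F$ agrees with $\E$ outside a compact subset of a ball of radius $r_0$. Minimizers have this property.

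The \emph{reference cones} are a hyperplane, three half-hyperplanes meeting at $120$ degrees, and, if $n=3$, the cone over the edges of a regular tetrahedron. Every tangent cone to the boundary of a $(\Lambda,r_0)$-minimizing cluster is isometric to one of them. We shall use the following uniform version of this fact. For $n=3$ it is Taylor's theorem \cite{Tay} with the estimates of David \cite{Dav}, in the local form for sequences given in \cite{LM}. For $n=2$ see \cite{CLM1}.

\begin{theorem}\label{thm reg}
There is $\s\in(0,1)$ with the following property. Let $\E\in\Min(m)$, and let $\E_k$ be $(\Lambda,r_0)$-minimizing clusters with $\dd(\E_k,\E)\to0$ and $P(\E_k)\to P(\E)$. Then $\pa\E_k\to\pa\E$ in the Hausdorff distance. Moreover, for every $x\in\pa\E$ there are a reference cone $K$, a ball $B$ centered at $0$ and, along a subsequence, $C^{1,\s}$-diffeomorphisms $\Phi,\Phi_k$ of $B$ onto open subsets of $\M$, such that $\Phi(0)=x$, $\nabla\Phi(0)$ is an isometry,
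\[
\Phi(K\cap B)=\pa\E\cap\Phi(B)\,,\qquad \Phi_k(K\cap B)=\pa\E_k\cap\Phi_k(B)\,,
\]
the maps $\Phi_k$ are bounded in $C^{1,\s}$, and $\Phi_k\to\Phi$ in $C^1$.
\end{theorem}

We write $\delta P_\E[Y]$ and $\delta V_\E[Y]\in\R^N$ for the first variations of perimeter and volume along a vector field $Y$. If $\vol(\E)\in\Omega$, there are smooth, compactly supported fields $T_1,\dots,T_N$ such that the vectors $\delta V_\E[T_j]$ form the standard basis of $\R^N$; see \cite[Section 29.5]{Mag}. Deforming a minimizer along these fields shows that $I$ is upper semicontinuous on $\Omega$.

\begin{lemma}\label{lemma compact}
If $\vol(\F_k)\to m\in\Omega$ and $\limsup_kP(\F_k)\le I(m)$, then a subsequence of translates of $\F_k$ converges in $\dd$ to an element of $\Min(m)$. In particular, $I$ is continuous on $\Omega$.
\end{lemma}

\begin{proof}
On a torus this is the compactness theorem for sets of finite perimeter. Let $\M=\R^n$, and extend $I$ to $[0,\infty)^N$ by allowing empty chambers.

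\medskip\noindent{\it Step one}: The extension is continuous. Indeed, let $a,b$ range in a bounded set, with $|a-b|\le\e<1$. Take a minimizer for $a$, merge into the exterior its chambers of volume at most $\sqrt\e$, and scale it by $(1-\sqrt\e)^{1/n}$. The perimeter does not increase, and the $h$th volume is now between $b_h-C\sqrt\e$ and $b_h$. Adding $N$ disjoint balls gives $I(b)\le I(a)+C\e^{(n-1)/2n}$.

\medskip\noindent{\it Step two}: If $a,b\ne0$, then $I(a+b)<I(a)+I(b)$. Indeed, translate a minimizer for $a$ towards a minimizer for $b$ until they first touch. Their union has volume $a+b$ and perimeter at most $I(a)+I(b)$. If the strict inequality failed, the union would be a minimizer and its perimeter measure would be the sum of the two perimeter measures. Its density at a contact point would then be at least $2$, while all the reference cones have density less than $2$.

\medskip\noindent{\it Step three}: The sets $U_k=\bigcup_{h\ge1}\F_k(h)$ have bounded perimeter and volume bounded from below. Hence, up to translations and subsequences, $\F_k$ converges locally to a cluster with volume $a\ne0$. By the coarea formula there are radii $R_k\to\infty$ such that the part of $\F_k$ in $B_{R_k}$ has volume tending to $a$, and the area of $U_k\cap\pa B_{R_k}$ tends to zero. Cutting along $\pa B_{R_k}$ and using step one, we find $I(m)\ge I(a)+I(m-a)$. Thus $a=m$ by step two. The convergence therefore holds in $\dd$, and the limit is a minimizer by lower semicontinuity.
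\end{proof}

We call $\E'$ an \emph{$\eta$-quasiminimizer} if
\[
P(\E')\le P(\F)+\eta\,\dd(\F,\E')\qquad\text{whenever }\vol(\F)=\vol(\E')\,.
\]
Given $\E\in\Min(m)$, we say that $(\E_k,\eta_k)$ is an \emph{approximating sequence} for $\E$ if $\E_k$ is an $\eta_k$-quasiminimizer, $\eta_k\to0$, $\dd(\E_k,\E)\to0$ and $P(\E_k)\to P(\E)$.

\begin{lemma}\label{lemma multipliers}
Let $(\E_k,\eta_k)$ be an approximating sequence for $\E$. For $k$ large, $\E_k$ is $(\Lambda,r_0)$-minimizing, with $\Lambda$ and $r_0$ independent of $k$. Moreover, there are $\lambda^k\in\R^N$ and vector fields $H_k$ on $\pa\E_k$ such that
\begin{equation}\label{almost stationary}
\delta P_{\E_k}[Y]-\lambda^k\cdot\delta V_{\E_k}[Y]=\int_{\pa\E_k}H_k\cdot Y\,,\qquad |H_k|\le C\eta_k\,,
\end{equation}
for every Lipschitz vector field $Y$ on $\pa\E_k$. Finally, $\lambda^k\to\lambda^*$, where $\delta P_\E=\lambda^*\cdot\delta V_\E$.
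\end{lemma}

The components of $\lambda^*$ are the \emph{pressures} of $\E$.

\begin{proof}
Let $\F$ agree with $\E_k$ outside a small ball. Almgren's volume-fixing variations give a cluster $\F'$ with $\vol(\F')=\vol(\E_k)$ and
\[
P(\F')\le P(\F)+C\,\dd(\F,\E_k)\,,\qquad \dd(\F',\E_k)\le C\,\dd(\F,\E_k)\,,
\]
where $C$ and the radius of the ball are independent of $k$; see \cite[Sections 29.5--29.6]{Mag}, \cite[Theorem C.1]{CLM1} and, on tori, \cite[Lemma 4.1]{CM}. Comparing $\E_k$ with $\F'$ proves the first assertion.

The matrices $M_k$ with columns $\delta V_{\E_k}[T_j]$ converge to the identity. Given a smooth $Y$, set $s=-M_k^{-1}\delta V_{\E_k}[Y]$ and $\tilde Y=Y+\sum_js_jT_j$. Then $|s|\le C\int_{\pa\E_k}|Y|$ and $\delta V_{\E_k}[\tilde Y]=0$. By the implicit function theorem, $\tilde Y$ is the initial velocity of a family of diffeomorphisms preserving the volumes of $\E_k$. At time $t$ these move $\E_k$ by at most $|t|\int_{\pa\E_k}|\tilde Y|+o(t)$ in the distance $\dd$. Therefore
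\[
|\delta P_{\E_k}[\tilde Y]|\le\eta_k\int_{\pa\E_k}|\tilde Y|\le C\eta_k\int_{\pa\E_k}|Y|\,.
\]
By duality, this is \eqref{almost stationary} with $\lambda^k=M_k^{-\top}(\delta P_{\E_k}[T_j])_j$. To pass to a Lipschitz $Y$, extend it to $\M$ and mollify it: the tangential gradients converge weakly$^*$ on each interface. The same argument applies to $\E$ with $\eta=0$, and $\lambda^k\to\lambda^*$ by Theorem \ref{thm reg}.
\end{proof}

\section{Small deformations of a minimizing cluster}\label{sec chart}

In this section and in the next one we fix $\E\in\Min(m)$, with pressures $\lambda^*$, and set $S=\pa\E$. The \emph{faces} $S_{hl}$ are the closures of the interfaces between $\E(h)$ and $\E(l)$. They have constant mean curvature, and are oriented by the outer normal $\nu$ of $\E(h)$. We denote by $\Sigma_Y$ the set of triple junctions and by $\Sigma_T$ the finite set of tetrahedral points. If $n=2$, then $\Sigma_Y$ is finite and $\Sigma_T$ is empty, and everything concerning $\Sigma_T$ should be ignored. We fix a smooth function $r:S\setminus\Sigma_T\to(0,1]$ with $r\le\dist(\cdot,\Sigma_T)$ and with equality near $\Sigma_T$.

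Away from $\Sigma_T$ the faces are smooth up to $\Sigma_Y$. Indeed, the partial hodograph transform of \cite[Section 5]{KNS} turns a $C^{1,\s}$ triple junction of surfaces with constant mean curvature into a solution of an elliptic boundary value problem, to which Schauder estimates apply. If $p\in\Sigma_T$, then $(S-p)/t$ converges in $C^{1,\s}$ to the tangent cone at $p$ as $t\to0$. The same estimates then show that
\begin{equation}\label{blowup}
\text{this convergence is smooth, face by face, on every annulus.}
\end{equation}

\medskip\noindent{\bf Normal fields:} Near a point of $\Sigma_Y$, orient the three faces by normals $\nu_1,\nu_2,\nu_3$ whose sum vanishes on $\Sigma_Y$. A normal field, given by $u_j\nu_j$ on the $j$th face, is \emph{compatible} if $u_1+u_2+u_3=0$ on $\Sigma_Y$. On each face we identify normal fields with scalar functions.

Let $Q$ be the intersection of the tetrahedral cone with the unit sphere. The form $\int_Q|\varphi'|^2$, defined on compatible $H^1$ fields, has a discrete spectrum $\{\mu_j^2\}$ in $L^2(Q)$, where $0\le\mu_j\to\infty$. We fix
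\begin{equation}\label{gamma}
\g\in(0,\s)\qquad\text{such that }1+\g\ne\mu_j\text{ for every }j\,.
\end{equation}
For a function or tensor $g$ defined on the faces, $i\in\{0,1\}$ and $b\in\R$, we set
\[
\|g\|_{i,b}=\sup_{x\in S\setminus\Sigma_T}r(x)^{-b}\,\big\|g(x+r(x)\,\cdot\,)\big\|_{C^{i,\g}}\,,
\]
where the H\"older norm is taken on each rescaled face, inside $B_{1/2}$. Let $\X$ be the Banach space of compatible normal fields with $\|u\|_{1,1+\g}<\infty$. Weighted spaces of this type are customary near conical points; see, for example, \cite{CHS,LMO}.

\medskip\noindent{\bf Tangential corrections:} To keep the faces attached we must add a tangential component to a normal field, as in \cite{DGK}. For $y\in\Sigma_Y$ and $0\le\rho\le\e\,r(y)$, let $x_j(y,\rho)$ be the point at distance $\rho$ along the geodesic of the $j$th face which leaves $y$ orthogonally to $\Sigma_Y$. Let $e_j=\pa_\rho x_j$. By \eqref{blowup}, for $\e$ small these are coordinates on disjoint collars, with scale-invariant bounds on all derivatives. We call the three points $x_j(y,\rho)$ \emph{associated}.

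Fix $\chi\in C_c^\infty([0,1))$ with $\chi=1$ near $0$. At $x_j=x_j(y,\rho)$ define
\begin{equation}\label{X}
Xu(x_j)=u_j(x_j)\,\nu_j(x_j)+\chi\Big(\frac{\rho}{\e r(y)}\Big)\,\big(v\cdot e_j(y)\big)\,e_j(x_j)\,,\qquad v=\frac23\sum_{l=1}^3u_l(x_l)\,\nu_l(y)\,,
\end{equation}
and set $Xu=u\,\nu$ outside the collars. If $u$ is compatible, then $v\cdot\nu_j(y)=u_j(y)$ when $\rho=0$, so that $Xu=v$ on $\Sigma_Y$ from all three sides. Thus $Xu$ is continuous on $S$, its normal component is $u$, and $\|Xu\|_{1,1+\g}\le C\|u\|_{1,1+\g}$.

\medskip\noindent{\bf The chart:} Choose smooth cut-off functions $\chi_p$, $p\in\Sigma_T$, with small disjoint supports and with $\chi_p=1$ near $p$. Let $\Xi$ be the finite-dimensional space of families $\xi=(b_p,A_p)_{p\in\Sigma_T}$, where $b_p\in\R^3$ and $A_p$ is a skew-symmetric matrix. We set
\[
\Psi_\xi(x)=x+\sum_{p\in\Sigma_T}\chi_p(x)\big(b_p+(e^{A_p}-\Id)(x-p)\big)\,,\qquad f_{\xi,u}=\Psi_\xi+Xu\,.
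\]
Notice that $\Psi_\xi$ is a rigid motion near each $p$.

Since $S$ is compact and locally diffeomorphic to a reference cone, the intrinsic and ambient distances are locally comparable on $S$. Hence, for $(\xi,u)$ small in $\Xi\times\X$, the map $f=f_{\xi,u}$ extends to a Lipschitz-small perturbation of the identity of $\M$. This extension maps $\E$ to a cluster $\E_f$ with $\pa\E_f=f(S)$. Let $\mathbf n_f={\rm cof}(\nabla f)\nu$, which only depends on the tangential gradient of $f$, and let $f_t=\Id+t(f-\Id)$. The perimeter and the volumes of $\E_f$ are
\begin{equation}\label{AV}
A(f)=\int_S|\mathbf n_f|\,,\qquad V_h(f)=m_h+\int_0^1\!\!\int_{\pa\E(h)}(f-\Id)\cdot\mathbf n_{f_t}\,dt\,.
\end{equation}
Estimating the volume swept by the linear homotopy between two such maps gives
\begin{equation}\label{swept}
\dd(\E_f,\E_{f'})\le C\,\|f-f'\|_{C^0(S)}\,.
\end{equation}

\begin{proposition}\label{prop chart}
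Let $(\E_k,\eta_k)$ be an approximating sequence for $\E$. Along a subsequence, there are $(\xi_k,u_k)\to0$ in $\Xi\times\X$ such that $\E_k=\E_{f_k}$, where $f_k=f_{\xi_k,u_k}$.
\end{proposition}

\begin{proof}
By Lemma \ref{lemma multipliers} we can cover $S$ with finitely many charts $\Phi,\Phi_k$ as in Theorem \ref{thm reg}. These include a chart centered at each point of $\Sigma_T$.

\medskip\noindent{\it Step one}: We choose $\xi_k$. In the chart centered at $p\in\Sigma_T$, let $p_k=\Phi_k(0)$. The four edge directions of $\pa\E_k$ at $p_k$ converge to those of $S$ at $p$, and both quadruples are the vertices of a regular tetrahedron. They are thus related by rotations $e^{A_p}$ converging to the identity. Together with $b_p=p_k-p$, this defines $\xi_k\to0$. We write $\Psi_k=\Psi_{\xi_k}$.

In each chart, a face corresponds to part of a hyperplane $\{\ell=0\}$, with $\ell$ linear. The corresponding face of $\pa\E_k$ lies in the zero set of $G_k=\ell\circ\Phi_k^{-1}$. The functions $G_k$ are bounded in $C^{1,\s}$, and they converge in $C^1$ to a function which vanishes on the face of $S$ and has non-zero gradient. So, on that face, $G_k\circ\Psi_k$ is bounded in $C^{1,\s}$ and tends to zero in $C^1$. In the chart centered at $p$, this function and its tangential gradient vanish at $p$, by our choice of $\xi_k$.

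Fix $x\in S\setminus\Sigma_T$, and rescale both the variables and the values of $G_k$ by $1/r$, where $r=r(x)$. By the above, near $x$ we have
\begin{equation}\label{data}
\|G_k\circ\Psi_k\|_{C^1}=o(1)\,,\qquad\|G_k\circ\Psi_k\|_{C^{1,\s}}+[\nabla G_k]_{C^{0,\s}}\le C\,r^\s\,,
\end{equation}
uniformly in $x$.

\medskip\noindent{\it Step two}: We solve for $u_k$. At each triple of associated points, consider the system
\begin{equation}\label{system}
G_{k,j}\big(\Psi_k(x_j)+Xu(x_j)\big)=0\,,\qquad j=1,2,3\,,
\end{equation}
where $G_{k,j}$ corresponds to the $j$th face. By \eqref{X}, it only involves the three numbers $u_j(x_j)$, on which we impose no constraint. Outside the collars we consider the analogous scalar equation. Near a point of $\Sigma_Y\cup\Sigma_T$ we write all the equations in the same chart.

Since $e_j$ is tangent to the $j$th face, the Jacobian of \eqref{system} with respect to the unknowns is, up to $o(1)$, a diagonal matrix with bounded inverse. By \eqref{data} and the implicit function theorem there is a unique small solution $u_k$. In rescaled variables it satisfies $\|u_k\|_{C^1}=o(1)$ and $|u_k|\le Cr^\s$.

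Write $Xu=\mathsf X(x)u$, with $\mathsf X$ a matrix, and differentiate \eqref{system}. We see that $\nabla u_k$ is obtained by applying a matrix, bounded in $C^{0,\s}$, to
\[
\nabla(G_k\circ\Psi_k)+\big(\nabla G_k(\Psi_k+\mathsf Xu_k)-\nabla G_k(\Psi_k)\big)\nabla\Psi_k+\nabla G_k(\Psi_k+\mathsf Xu_k)\,(\nabla\mathsf X)\,u_k\,.
\]
By \eqref{data}, this gives first $|\nabla u_k|\le Cr^\s$ and then $\|u_k\|_{C^{1,\s}}\le Cr^\s$. Interpolating,
\[
\|u_k\|_{C^{1,\g}}\le C\,\|u_k\|_{C^1}^{1-\g/\s}\,\|u_k\|_{C^{1,\s}}^{\g/\s}=o(1)\,r^\g\,.
\]
In the original variables, this says that $\|u_k\|_{1,1+\g}\to0$.

\medskip\noindent{\it Step three}: We check that $u_k$ is compatible and globally defined. If $y\in\Sigma_Y$, there is a vector $v$ orthogonal to $\Sigma_Y$ at $y$, with $|v|=o(r(y))$, such that $\Psi_k(y)+v$ lies on the corresponding triple junction of $\pa\E_k$. The numbers $v\cdot\nu_j(y)$ solve \eqref{system} and have zero sum. By uniqueness they are the values of $u_k$ at $y$.

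Near the center of a chart, $\Phi_k^{-1}\circ f_k\circ\Phi$ is now a Lipschitz-small perturbation of the identity of $K$. It maps each face into its hyperplane, each edge into its line, and the vertex, if any, to itself. It therefore maps each face into itself, and its image contains a fixed neighborhood of $0$ in $K$. In particular, the local solutions take values in the actual faces of $\pa\E_k$, so they agree on overlaps by uniqueness.

By Hausdorff convergence, $f_k(S)=\pa\E_k$. Finally, each of the finitely many components of $\M\setminus f_k(S)$ lies in a single chamber of $\E_k$. Since $\dd(\E_k,\E)\to0$, for $k$ large the labels are those of $\E_{f_k}$.
\end{proof}

\section{A {\L}ojasiewicz inequality for the Euler--Lagrange operator}\label{sec EL}

A \emph{test field} is a compatible normal field which is Lipschitz on each face and vanishes near $\Sigma_T$. Let $\Y$ be the space of functionals on test fields of the form
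\begin{equation}\label{Y}
\varphi\mapsto\int_SF\cdot\nabla\varphi+g\,\varphi\,,\qquad\text{where }\|F\|_{0,\g}+\sup r^{1-\g}|g|<\infty\,.
\end{equation}
With the quotient norm, $\Y$ is a Banach space.

\begin{lemma}\label{lemma fredholm}
The operator $L:\X\to\Y$ defined by $Lu[\varphi]=\int_S\nabla u\cdot\nabla\varphi$ is Fredholm.
\end{lemma}

\begin{proof}
Using $\Phi$, identify $S$ near each $p\in\Sigma_T$ with the tetrahedral cone $K$. The induced metric differs from that of $K$ by $O(r^\s)$ in rescaled $C^{0,\g}$ norms. By means of a cut-off function, modify it into a metric which equals that of $K$ near each $p$. For $t\in[0,1]$, let $L_t$ be the operator associated with the linear interpolation of the two metrics, so that $L_0=L$.

\medskip\noindent{\it Step one}: We have local Schauder estimates. Near a point of $\Sigma_Y$, flatten the three faces, with a common parameter along $\Sigma_Y$, and freeze the coefficients. After a linear change of variables on each face, $(u_1,u_2,u_3)$ is a map on a half-ball, with the standard Dirichlet form and the constraint $u_1+u_2+u_3=0$ on the flat boundary. This splits into a Dirichlet problem for the component along $(1,1,1)$ and two Neumann problems for the orthogonal components.

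The Schauder theory for equations in divergence form thus applies. If $u$ is compatible and locally $H^1$, and $L_tu\in\Y$, then $u$ is locally $C^{1,\g}$. Moreover, with $r=r(x)$,
\begin{equation}\label{schauder}
\|u(x+r\,\cdot\,)\|_{C^{1,\g}(B_{1/2})}\le C\,r^{1+\g}\|L_tu\|_\Y+C\,\|u(x+r\,\cdot\,)\|_{L^2(B_{3/4})}\,.
\end{equation}

\medskip\noindent{\it Step two}: On the whole cone $K$, with $r=|x|$, the corresponding operator $L_K$ is an isomorphism between the corresponding spaces. In the variable $\tau=-\log r$, it becomes $-\pa_\tau^2+D$ on $\R\times Q$, where $D$ has eigenvalues $\mu_j^2$. Let $a=1+\g$. Since $a\neq\mu_j$, no non-zero solution of $c''=\mu_j^2c$ is $O(e^{-a\tau})$ on the whole line. Hence $L_K$ is injective.

By \eqref{gamma}, there is $\omega\in(0,1)$ such that $[a-\omega,a+\omega]$ contains no $\mu_j$. For $b$ in this interval and $\zeta\in\R$,
\[
|(\zeta+\mathrm ib)^2+\mu_j^2|\ge c\,(1+\zeta^2+\mu_j^2)\,.
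\]
By Fourier transform in $\tau$, the operator is an isomorphism from $e^{-b\tau}H^1$ onto $e^{-b\tau}H^{-1}$. On compactly supported data the inverse does not depend on $b$, as one sees on each eigenspace of $D$.

By a partition of unity, write a datum of unit norm in $\Y$ as a sum of pieces supported in $\{|\tau-i|<1\}$, $i\in\mathbb Z$. The $i$th piece has $H^{-1}$ norm at most $Ce^{-ai}$. Taking $b=a\pm\omega$, we see that the corresponding solution has $H^1$ norm at most $Ce^{-aj-\omega|i-j|}$ on $\{|\tau-j|<1\}$. Summing over $i$ and using \eqref{schauder}, we obtain a solution with $\|u\|_{1,a}\le C$.

\medskip\noindent{\it Step three}: Each $L_t$ has closed range and finite-dimensional kernel. Let $\psi$ be a cut-off function equal to $1$ on $\{r\le r_1\}$ and supported in $\{r\le2r_1\}$, with $r_1$ small. By step two,
\[
\|\psi u\|_\X\le C\|L_K(\psi u)\|_\Y\le C\|L_t(\psi u)\|_\Y+C\,r_1^\s\,\|\psi u\|_\X\,,
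\]
and the last term can be absorbed. The commutator of $L_t$ and $\psi$ is bounded by the $C^1$ norm of $u$ on $\{r\ge r_1\}$. Using \eqref{schauder} on that set, we find
\[
\|u\|_\X\le C\,\|L_tu\|_\Y+C\sup_{\{r\ge r_2\}}|u|
\]
for some $r_2>0$. The last term is a compact seminorm on $\X$, and the claim follows.

\medskip\noindent{\it Step four}: The index is constant along continuous families of semi-Fredholm operators. It is thus enough to show that the range of $L_1$ has finite codimension. Given $y\in\Y$, step two and a cut-off give $u'\in\X$, depending linearly on $y$, such that $y-L_1u'$ vanishes in a fixed neighborhood of $\Sigma_T$. This functional is bounded on compatible $H^1$ fields. Under finitely many linear conditions, it equals $L_1u''$ for some such field $u''$.

Near $p\in\Sigma_T$, the field $u''$ is harmonic on $K$ with finite energy. Thus $u''=\sum_jc_j\,r^{\mu_j}\varphi_j$, where $\varphi_j$ are the eigenfunctions of $D$. Impose the finitely many further conditions $c_j=0$ for $\mu_j<1+\g$. Then $u''\in\X$ by \eqref{schauder}, and $y=L_1(u'+u'')$.
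\end{proof}

For $w=(\xi,u,\lambda-\lambda^*)$ in a neighborhood of $0$ in $\mathcal W=\Xi\times\X\times\R^N$, we write $f_w=f_{\xi,u}$ and define
\[
\LL(w)=A(f_w)-\lambda\cdot(V(f_w)-m)\,,\qquad \G=(\pa_\xi\LL,\pa_u\LL,\pa_\lambda\LL)\,.
\]
By \eqref{AV}, $\LL$ is analytic. We regard $\pa_u\LL$ as a functional on test fields. Cutting off an element of $\X$ near $\Sigma_T$ produces a small error in $C^1$. Therefore $\G(w)=0$ implies $D\LL(w)=0$.

\begin{proposition}\label{prop G}
The map $\G$ is analytic from a neighborhood of $0$ in $\mathcal W$ to $\Xi^*\times\Y\times\R^N$. Moreover, $\G(0)=0$ and $D\G(0)$ is Fredholm.
\end{proposition}

\begin{proof}
{\it Step one}: We prove analyticity, which is only in question for $\pa_u\LL$. Set $J(\nabla f)=|\mathbf n_f|$ and $\lambda_0=\lambda_0^*=0$. Then $\pa_u\LL(w)[\varphi]=\mathcal H(f_w,\lambda)[X\varphi]$, where
\[
\mathcal H(f,\lambda)[Y]=\sum_{h<l}\int_{S_{hl}}DJ(\nabla f):\nabla Y-(\lambda_h-\lambda_l)\,\mathbf n_f\cdot Y\,.
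\]
Let $\Y'$ be the space of functionals as in \eqref{Y}, now acting on Lipschitz vector fields on $S$ which vanish near $\Sigma_T$. By \eqref{X} and a change of variables between associated points, composition with $X$ is bounded from $\Y'$ to $\Y$. So it is enough to show that $w\mapsto\mathcal H(f_w,\lambda)$ is analytic with values in $\Y'$.

The functions with $\|\cdot\|_{0,0}<\infty$ form a Banach algebra, on which $J$ and its derivatives act analytically near $\nabla\Id$. Thus
\[
DJ(\nabla f_w)-DJ(\nabla\Psi_\xi)=\Big(\int_0^1D^2J(\nabla\Psi_\xi+t\nabla Xu)\,dt\Big)\nabla Xu
\]
is analytic in $w$ for the norm $\|\cdot\|_{0,\g}$. The terms containing $\mathbf n_f$ are polynomial in $\nabla f$, with values in $L^\infty$.

It remains to consider $\mathcal H(\Psi_\xi,\lambda)$. Split the test field by a fixed partition of unity. Away from $\Sigma_T$ the weights play no role. Near $p\in\Sigma_T$ the map $\Psi_\xi$ is a rigid motion and $\E$ is stationary, so that
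\[
\mathcal H(\Psi_\xi,\lambda)[Y]=\sum_{h<l}\int_{S_{hl}}(\lambda_h^*-\lambda_l^*-\lambda_h+\lambda_l)\,e^{A_p}\nu\cdot Y\,.
\]
This is analytic with values in $\Y'$. Stationarity also gives $\G(0)=0$.

\medskip\noindent{\it Step two}: Apart from finite-dimensional blocks, $D\G(0)$ is the operator $\X\to\Y$ given by the Hessian $\pa_u^2\LL(0)$. We show that this differs from $L$ by a compact operator.

Split the gradient of a vector field $Y$ along a face into its normal and tangential parts. The Hessian of the area is
\[
\int_S|(\nabla Y)^\perp|^2+2\det(\nabla Y)^{\rm tan}\,,
\]
where the determinant is absent if $n=2$. In a collar, $Y=Xu$ has the form $u\nu+q\,e$, where $e=e_j$ and $q$ is a linear combination of the values of $u$ at the associated points. Let $B=\nabla\nu$ be the second fundamental form. Then
\[
(\nabla Y)^\perp=\nabla u-q\,Be\,,\qquad(\nabla Y)^{\rm tan}=e\otimes\nabla q+q\,(\nabla e)^{\rm tan}+u\,B\,.
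\]
Since $e\otimes\nabla q$ has rank at most one, the only term of the Hessian which is quadratic in first derivatives is $|\nabla u|^2$. Each of the other terms contains a factor $B$ or $(\nabla e)^{\rm tan}$. Both vanish on the cone, so by \eqref{blowup} they are $o(1/r)$ as $r\to0$, in rescaled H\"older norms. The Hessian of the volumes is bilinear in $Y$ and $\nabla Y$, with bounded coefficients.

Consequently, $\pa_u^2\LL(0)[u,\varphi]-Lu[\varphi]$ is a sum of integrals of terms
\[
b\,u\,\nabla\varphi\,,\qquad b\,\varphi\,\nabla u\,,\qquad c\,u\,\varphi\,,
\]
with $u$ and $\varphi$ evaluated at equal or associated points, and with $b=o(1/r)$, $c=o(1/r^2)$. The part supported in $\{r\le r_1\}$ has norm tending to zero with $r_1$. The remaining part is compact, by the compactness of the embeddings $C^{1,\g}\subset C^{0,\g}\subset L^\infty$. We conclude by Lemma \ref{lemma fredholm}.
\end{proof}

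We next recall the Lyapunov--Schmidt reduction, in the form we need.

\begin{lemma}\label{lemma LS}
Let $\G$ be an analytic map between Banach spaces, defined near $0$, with $\G(0)=0$ and $D\G(0)$ Fredholm. There are $d\ge0$ and analytic maps $\Theta$ and $G$ defined near $0\in\R^d$, with $G$ taking values in a finite-dimensional space and $\Theta(0)=0$, such that:
\begin{itemize}
\item[(i)] near $0$, the map $\Theta$ is a homeomorphism from $G^{-1}(0)$ onto $\G^{-1}(0)$;
\item[(ii)] there are $\theta\in(0,1]$ and $C$ such that, for every small $w$, there is $z\in\G^{-1}(0)$ with $\|w-z\|\le C\|\G(w)\|^\theta$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\pi$ and $\Pi$ be bounded projections onto the kernel, identified with $\R^d$, and onto the range of $D\G(0)$. By the analytic inverse function theorem, $w\mapsto(\pi w,\Pi\G(w))$ is a local analytic diffeomorphism. Let $\Theta(y)$ be the preimage of $(y,0)$, and let $G=(\Id-\Pi)\,\G\circ\Theta$. Then (i) holds.

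For $w$ small and $y=\pi w$ we have $\|w-\Theta(y)\|\le C\|\G(w)\|$, and hence $|G(y)|\le C\|\G(w)\|$. {\L}ojasiewicz's inequality \cite{Loj,BM} states that $\dist(y,G^{-1}(0))\le C|G(y)|^\theta$ near $0$, for some $\theta\in(0,1]$. This proves (ii).
\end{proof}

\begin{theorem}\label{thm local}
For every $\E\in\Min(m)$ there are $\theta\in(0,1]$ and $C$ with the following property. If $(\E_k,\eta_k)$ is an approximating sequence for $\E$, then along a subsequence there are $\E_k^*\in\Min(m)$ and homeomorphisms $g_k:\pa\E_k^*\to\pa\E_k$, of class $C^1$ on each face, such that
\begin{equation}\label{local}
\dd(\E_k,\E_k^*)+\|g_k-\Id\|_{C^1(\pa\E_k^*)}\le C\big(\eta_k+|\vol(\E_k)-m|\big)^\theta\,.
\end{equation}
\end{theorem}

\begin{proof}
{\it Step one}: Every small zero $z$ of $\G$ corresponds to a minimizer. Indeed, $z=\Theta(y)$, where $y$ is a critical point of the analytic function $\phi=\LL\circ\Theta$. {\L}ojasiewicz's gradient inequality $|\phi-\phi(0)|^{c}\le C|\nabla\phi|$, valid near $0$ for some $c\in(0,1)$, gives $\LL(z)=\LL(0)=I(m)$. Since $\pa_\lambda\LL(z)=0$, we have $V(f_z)=m$, and thus $A(f_z)=I(m)$.

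\medskip\noindent{\it Step two}: Take $(\xi_k,u_k)$ from Proposition \ref{prop chart} and $\lambda^k$ from Lemma \ref{lemma multipliers}. Then $w_k=(\xi_k,u_k,\lambda^k-\lambda^*)\to0$. Pulling back \eqref{almost stationary} by $f_k$, we find that
\[
\mathcal H(f_k,\lambda^k)[Y]=\int_S|\mathbf n_{f_k}|\,(H_k\circ f_k)\cdot Y
\]
for every Lipschitz vector field $Y$ on $S$. Taking $Y=X\varphi$ and $Y=\pa_\xi\Psi_\xi$, we obtain
\begin{equation}\label{residual}
\|\pa_u\LL(w_k)\|_\Y+|\pa_\xi\LL(w_k)|\le C\eta_k\,,\qquad\text{while}\quad\pa_\lambda\LL(w_k)=m-\vol(\E_k)\,.
\end{equation}
By Lemma \ref{lemma LS} there are zeros $z_k$ of $\G$ such that $\|w_k-z_k\|$ is bounded by the right-hand side of \eqref{local}. We set $\E_k^*=\E_{f_{z_k}}$ and $g_k=f_k\circ f_{z_k}^{-1}$. The conclusion follows from step one and \eqref{swept}.
\end{proof}

\section{Proof of Theorems \ref{thm main}, \ref{thm volumes} and \ref{thm profile}}\label{sec proofs}

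\begin{proof}[Proof of Theorem \ref{thm main}]
Let $C_0=4\sum_hm_h$, so that $\alpha(\F)\le C_0/2$ whenever $\vol(\F)=m$. If the theorem fails, then for every $k\ge2$ there is $\F_k$ with $\vol(\F_k)=m$ and
\begin{equation}\label{contra}
0<\delta_k:=P(\F_k)-I(m)<\big(\alpha(\F_k)/C_0\big)^k\,.
\end{equation}
In particular $\delta_k\to0$. By Lemma \ref{lemma compact}, up to translations and subsequences, $\dd(\F_k,\E)\to0$ for some $\E\in\Min(m)$. Let $\theta$ be the exponent associated with $\E$ by Theorem \ref{thm local}, and set $\eta_k=\delta_k^{1/(1+\theta)}$.

The measurable partitions with volume $m$ form a complete metric space for $\dd$, on which $P$ is lower semicontinuous. Ekeland's principle \cite{Eke} therefore gives an $\eta_k$-quasiminimizer $\E_k$ with $\vol(\E_k)=m$ and
\[
P(\E_k)+\eta_k\,\dd(\E_k,\F_k)\le P(\F_k)\,.
\]
Hence $\dd(\E_k,\F_k)\le\delta_k/\eta_k=\eta_k^\theta$, and $(\E_k,\eta_k)$ is an approximating sequence for $\E$. By Theorem \ref{thm local}, along a subsequence,
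\[
\alpha(\F_k)\le\dd(\F_k,\E_k)+\dd(\E_k,\E_k^*)\le C\,\delta_k^{\theta/(1+\theta)}\le C\big(\alpha(\F_k)/C_0\big)^{k\theta/(1+\theta)}\,.
\]
Since $0<\alpha(\F_k)/C_0\le1/2$, this is impossible for $k$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm volumes}]
Otherwise there are $m^k\to m$ and $\E_k\in\Min(m^k)$ for which the conclusion fails with $C=k$ and $\theta=1/k$. By Lemma \ref{lemma compact}, up to translations and subsequences, $(\E_k,0)$ is an approximating sequence for some $\E\in\Min(m)$. This contradicts \eqref{local} for $k$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm profile}]
Fix $m\in\Omega$ and $\E\in\Min(m)$. We drop the volume constraint and apply Lemma \ref{lemma LS} to $(\pa_\xi\LL,\pa_u\LL)$, whose differential is again Fredholm. With the resulting maps $\Theta$ and $G$, and with $\rho>0$ small, set
\[
Z_\E=\Big\{\big(V(f_{\Theta(y)}),A(f_{\Theta(y)})\big):G(y)=0\,,\ |y|\le\rho\Big\}\subset\R^N\times\R\,.
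\]
This is a compact subanalytic set. Each of its points is the volume and the perimeter of a cluster, so that $a\ge I(m')$ whenever $(m',a)\in Z_\E$.

There is $\e(\E)>0$ such that $(m',I(m'))\in Z_\E$ whenever some $\E'\in\Min(m')$ satisfies $\dd(\E',\E)<\e(\E)$. Indeed, a sequence of counterexamples would be an approximating sequence with $\eta_k=0$. By \eqref{residual}, the corresponding points $w_k\to0$ would be zeros of $(\pa_\xi\LL,\pa_u\LL)$, and Lemma \ref{lemma LS}(i) would give a contradiction.

By Lemma \ref{lemma compact}, there are finitely many $\E^1,\dots,\E^q\in\Min(m)$ such that every minimizer with volume close to $m$ has a translate within distance $\e(\E^i)$ of some $\E^i$. Thus, for $m'$ near $m$,
\[
I(m')=\min\big\{a:(m',a)\in Z_{\E^1}\cup\dots\cup Z_{\E^q}\big\}\,.
\]
Bounded subanalytic sets are stable under projections and differences \cite{BM}, so $I$ is subanalytic near $m$. By Tamm's theorem \cite{Tam}, the points near which a continuous subanalytic function fails to be analytic form a closed subanalytic set of positive codimension.

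Finally, let $\E\in\Min(m)$ have pressures $\lambda^*$. Deforming $\E$ along $T_1,\dots,T_N$ gives $I(m+t)\le I(m)+\lambda^*\cdot t+O(|t|^2)$. Hence $\lambda^*=\nabla I(m)$ wherever $I$ is differentiable.
\end{proof}

\end{document}
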